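\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{define}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\mass}{\mathfrak m}

\title[Modica's estimate and Brakke flows of networks]{Modica's estimate for multi-well potentials:\\ Brakke flows of networks from the Allen--Cahn system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength\parskip{5pt}
\begin{abstract}
We prove that every bounded solution $v:\R^2\to\R^m$ of $\Delta v=\nabla W(v)$ satisfies Modica's estimate $|\nabla v|^2\le 2W(v)$ when $W$ is the standard multi-well potential $\prod_i|z-a_i|^2$, with any number of wells in any position. The proof is a maximum principle for the sum of the singular values of $\nabla v$. We deduce that, in the plane, bounded solutions of the parabolic Allen--Cahn system with bounded energy converge along a subsequence to a Brakke flow of networks, for all time and through all topological changes. The flow is integral when the surface tensions are equal. In every higher dimension, the method gives a $C^2$-open set of $N$-well potentials for which both Modica's estimate and the convergence to a Brakke flow hold.
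\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The aim of this paper is to derive Brakke's motion by curvature of planar networks, for all time, from the standard diffuse interface model. This model is the Allen--Cahn system
\begin{equation}\label{AC}
\partial_tu=\Delta u-\e^{-2}\nabla W(u),\qquad u(\cdot,t):\Omega\subset\R^n\to\R^m,
\end{equation}
where $W\ge0$ vanishes at finitely many \emph{wells} $a_1,\dots,a_N$. The usual choice is
\begin{equation}\label{prod}
W(z)=\prod_{i=1}^N|z-a_i|^2 ,
\end{equation}
and the basic example is the triple well $|z^3-1|^2$ on $\mathbb C$.

Bronsard and Reitich \cite{BR} showed by formal asymptotics that, as $\e\to0$, the interfaces between the phases $\{u\approx a_i\}$ move by curvature and meet at triple junctions. Such a network changes its topology in finite time, and Brakke's formulation \cite{Brakke} allows the motion to continue. Brakke flows of networks have been constructed by a time discrete scheme \cite{KT,ST}. Tonegawa and Wickramasekera \cite{TW} proved that a planar integral Brakke flow which is weakly close to a static triple junction is smooth; see \cite{ST2} for higher dimensions. To apply this regularity theory to \eqref{AC}, one must first know that the limits of \eqref{AC} are integral Brakke flows.

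For scalar equations this is due to Ilmanen \cite{Ilmanen} and Tonegawa \cite{Tonegawa}. Their work, like the stationary theory \cite{HT}, rests on a one-sided bound for the \emph{discrepancy} $\frac\e2|\nabla u|^2-\frac1\e W(u)$. Its prototype is Modica's estimate \cite{Modica}
\begin{equation}\label{modica}
|\nabla v|^2\le 2W(v)
\end{equation}
for bounded entire solutions of $\Delta v=\nabla W(v)$. For systems, \eqref{modica} fails in general \cite{Smyrnelis,Sourdis}, and it has been asked under what conditions on $W$ it holds; see \cite{Alikakos} and \cite[Sec.\,1.3]{Bethuel}.

Much has been done without \eqref{modica}. Bethuel \cite{Bethuel} proved rectifiability of the limit interface for stationary solutions in the plane, and Dai, Fu, Wang and Wang \cite{DFWW} extended his analysis to the planar parabolic system. At that level of generality, part of the energy may be stored in oscillations along the interface (the \emph{pseudo-profiles} of \cite{Bethuel}), so that equipartition of energy fails. Laux and Simon \cite{LS} proved convergence to multiphase mean curvature flow assuming convergence of the energies. Fischer and Marveggio \cite{FM} proved it for a class of potentials as long as a strong solution exists. The work closest to ours is that of Laux and Takasao \cite{LT}, who recently obtained the first unconditional global convergence theorem to a multiphase Brakke flow, for well-prepared data and suitable multi-well potentials. We are not aware of an earlier result of this kind, or of a proof of \eqref{modica}, for the potentials \eqref{prod} with $N\geq3$.

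Our main results (Theorems \ref{mainmod}--\ref{mainconv} and Corollary \ref{maincor}) may be summarized as follows.

\noindent{\bf Theorem 1}. \emph{For the potential \eqref{prod}, with arbitrary $m\geq2$, $N$ and wells, every bounded entire solution on $\R^2$ satisfies Modica's estimate.}

\noindent{\bf Theorem 2}. \emph{For the potential \eqref{prod} and $n=2$, every bounded sequence of solutions of \eqref{AC} with $\e\to0$ and bounded energy has a subsequence converging to a Brakke flow which transports the phases. The density of the flow is a sum of surface tensions. In particular, for $|z^3-1|^2$ the limit is, after normalization, an integral Brakke flow.}

\noindent{\bf Theorem 3}. \emph{For every $n\geq2$ and $N\geq 3$, Modica's estimate on $\R^n$ and convergence to a Brakke flow hold for a non-empty $C^2$-open set of potentials with $N$ given wells.}

The data need not be well prepared, and the surface tensions need not be equal. Theorems 1 and 2 hold more generally when $\log W$ is subharmonic on every $2$-plane, under a mild non-degeneracy condition. We do not know whether they hold for \eqref{prod} when $n\ge3$; the potentials of Theorem 3 have strongly anisotropic wells. Nor do we claim that the limit has multiplicity one.

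\noindent{\bf An outline of the proofs:} For vector-valued $v$, the Laplacian of $\frac12|\nabla v|^2-W(v)$ has no sign at its critical points. We prove a \emph{stronger} estimate, in which $|\nabla v|$ is replaced by the sum $q$ of the singular values $s_\alpha$ of $\nabla v$. Rotating the frame which realizes this sum produces additional positive terms, and $P=\frac12q^2-W(v)$ satisfies
\begin{equation}\label{key}
\Delta P\ge\sum_{\alpha<\beta}s_\alpha s_\beta\Big(W_{\alpha\alpha}+W_{\beta\beta}-\frac{n(W_\alpha^2+W_\beta^2)}{q^2}\Big)-C|\nabla P|
\end{equation}
in the barrier sense. Here the derivatives of $W$ are taken along the singular directions of $\nabla v$. If $n=2$ and $P=0$, the bracket is exactly $W$ times the Laplacian of $\log W$ on a $2$-plane. If $S=\sup P$ were positive, the strong maximum principle would produce a bounded complete geodesic of the metric $(W+S)|dz|^2$. This is impossible because that metric has non-positive curvature. For $m=n=2$ the computation is reminiscent of the Bochner formulas of Schoen and Yau \cite{SY} for harmonic maps between surfaces.

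We use no parabolic version of \eqref{key}. At almost every time, a solution of \eqref{AC} is nearly stationary at scale $\e$, so the elliptic estimate suffices to remove the positive part of the discrepancy. For scalar equations this idea is found in \cite{Chen,RS,Sato}. It gives no rate, and hence no monotonicity formula. We obtain a lower density bound instead from the Fisher information method of De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. Rectifiability then follows from \cite{ADHR}, and it forces the tangential energy to vanish.

\noindent{\bf Organization of the paper:} Sec.\,2 contains the definitions and precise statements. Sec.\,3 proves \eqref{key} and Theorem 1. Sec.\,4 and Sec.\,5 give estimates for time slices of \eqref{AC}, and Sec.\,6 identifies the limits of these slices. Sec.\,7 completes the proof of convergence. Sec.\,8 constructs the potentials of Theorem 3.

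\section{Notation, background and the main theorems}
\subsection{Basic notation}
Throughout, $n,m\ge2$ and $\Omega\subset\R^n$ is open. For a matrix $A$ we write $|A|$ for the Euclidean norm and $\|A\|$ for the sum of the singular values. Thus $|A|\le\|A\|$. If $A$ has $n$ columns $A_\alpha$ and at least $n$ rows, then $\|A\|$ is the maximum of $\sum_\alpha e_\alpha\cdot A_\alpha$ over orthonormal systems $e_1,\dots,e_n$. For a $2$-dimensional subspace $L\subset\R^m$, let $\nabla_LW$ be the projection of $\nabla W$ onto $L$, and let $\Delta_LW$ be the trace of $D^2W$ on $L$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Rectifiable measures and Brakke flows}
A Radon measure $\mu$ on $\Omega$ is \emph{rectifiable} if $\mu=\theta\,\Ha^{n-1}\res\Gamma$ with $\Gamma$ countably $(n-1)$-rectifiable, and \emph{integral} if moreover $\theta$ is integer valued. We identify $\mu$ with the associated varifold. We write $\nu$ for a unit normal to $\Gamma$ and $\Pi=I-\nu\otimes\nu$. The measure $\mu$ has mean curvature $h$ if $\dv(\Pi\mu)=h\mu$ in the sense of distributions.

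\begin{define}
A family $\{\mu_t\}_{t\in[0,t_*)}$ of Radon measures on $\Omega$ is a \emph{Brakke flow} if, for a.e.\ $t$, $\mu_t$ is rectifiable with mean curvature $h\in L^2_{loc}(\mu_t)$, and
\begin{equation}\label{brakke}
\mu_t(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\phi|h|^2+\nabla\phi\cdot h+\partial_t\phi\big)\,d\mu_t\,dt
\end{equation}
for all $0\le t_1<t_2<t_*$ and all non-negative $\phi\in C^1_c(\Omega\times[0,t_*))$. The flow is \emph{integral} if $\mu_t$ is integral for a.e.\ $t$.
\end{define}

\begin{lemma}\label{divlem}
{\rm(1)} Let $F$ be an $\R^d$-valued Radon measure on an open subset of $\R^d$ such that $\dv F$ is a Radon measure. If $\Gamma$ is a $C^1$ hypersurface with unit normal $\nu$, then $\nu\cdot F\res\Gamma=0$.

{\rm(2)} Let $\mu$ be a Radon measure on $\Omega$, and let $A$ be a bounded $n\times n$ matrix field such that $\dv(A\mu)$ is a Radon measure. If ${\rm rank}\,A(x)\ge n-1$ and $\limsup_{r\to0}r^{1-n}\mu(B_r(x))>0$ for $\mu$-a.e.\ $x$, then $\mu$ is rectifiable.
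\end{lemma}
{\it Proof}. For (1), write $\Gamma=\{f=0\}$ locally, with $\nabla f\ne0$. Test $\dv F$ with $r\phi\,\chi(f/r)$, where $\chi\in C_c^1(\R)$ and $\chi'(0)=1$, and let $r\to0$. This gives $\int_\Gamma\phi\,\nabla f\cdot dF=0$ for every test function $\phi$. Part (2) is the rectifiability theorem of Arroyo-Rabasa, De Philippis, Hirsch and Rindler for the divergence operator; see \cite[Th.\,1.3 and Sec.\,3]{ADHR}. \hfill$\Box$

\subsection{Potentials and orbits}
We always assume
\begin{itemize}
\item[(A0)] $W\in C^\infty(\R^m)$ is non-negative, tends to $\infty$ at infinity, and has exactly $N\ge2$ zeros $a_1,\dots,a_N$, at each of which $D^2W$ is positive definite.
\end{itemize}
Let $\delta(z)=\min_i|z-a_i|$, and let $d_W$ be the distance defined by the length element $\sqrt{2W}\,|dz|$. The \emph{surface tensions} are $\sigma_{ij}=d_W(a_i,a_j)$.

An \emph{entire solution} is a smooth solution $v:\R^n\to\R^m$ of $\Delta v=\nabla W(v)$. An \emph{orbit of level $S$} is a solution $\gamma:\R\to\R^m$ of $\gamma''=\nabla W(\gamma)$ with $\frac12|\gamma'|^2=W(\gamma)+S$. Where $W+S>0$, it is a reparametrized geodesic of the metric $(W+S)|dz|^2$. A \emph{connecting orbit} is a non-constant bounded orbit with finite energy $\int_\R\frac12|\gamma'|^2+W(\gamma)$. Such an orbit has level $0$, avoids the wells, and tends to wells at $\pm\infty$. Its energy equals its $d_W$-length. Let $\mathcal E$ be the set of energies of connecting orbits.

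We say that $W$ has the \emph{Modica property in dimension $n$} if every bounded entire solution on $\R^n$ satisfies \eqref{modica}. Our condition for $n=2$ is
\begin{itemize}
\item[(B)] $W\Delta_LW\ge|\nabla_LW|^2$ on $\R^m$ for every $L$, and outside a set of $\Ha^2$ measure zero, $\Delta_LW>0$ for every $L$.
\end{itemize}

\subsection{Hypotheses and the main theorems}
\begin{thm}\label{mainmod}
Suppose that $W$ satisfies (A0) and (B). Then every bounded entire solution on $\R^2$ satisfies
\[
|\nabla v|^2\le\|\nabla v\|^2\le2W(v),
\]
and $\mathcal E\subset\{\sigma_{ij}:i\ne j\}$. The potential \eqref{prod} satisfies (A0) and (B) for any distinct points $a_1,\dots,a_N\in\R^m$, $N\geq2$.
\end{thm}

\begin{thm}\label{mainopen}
For $n\ge2$ and $N\ge3$, there exist $\eta>0$ and a potential $W_*$ on $\R^2$ which satisfies (A0), has its wells at the $N$-th roots of unity and has dihedral symmetry, such that the following holds. If $W$ satisfies (A0) with the same wells and $\|W-W_*\|_{C^2(\R^2)}<\eta$, then $W$ has the Modica property in dimension $n$. Moreover, up to reparametrization, at most one connecting orbit joins any two wells, and none joins a well to itself.
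\end{thm}

Let $0<t_*\le\infty$, $E_1<\infty$ and $\e_k\to0$. We consider maps $u_k$ such that
\begin{itemize}
\item[(A1)] $u_k$ is a smooth solution of \eqref{AC} with $\e=\e_k$ on $\Omega\times[0,t_*)$, and $|u_k|\le E_1$;
\item[(A2)] the energy densities $e_k=\frac{\e_k}2|\nabla u_k|^2+\frac1{\e_k}W(u_k)$ satisfy
\[
\sup_t\int_\Omega e_k\,dx+\int_0^{t_*}\!\!\int_\Omega\e_k|\partial_tu_k|^2\,dx\,dt\le E_1 .
\]
\end{itemize}
For the potentials \eqref{prod} and those constructed in Sec.\,8, we have $z\cdot\nabla W(z)>0$ for large $|z|$. Hence (A1) and (A2) hold with $t_*=\infty$ for the Cauchy problem, whenever the initial data are smooth, uniformly bounded and of uniformly bounded energy.

\begin{thm}\label{mainconv}
Assume (A0)--(A2), and suppose that $W$ has the Modica property in dimension $n$. Then the following hold along a subsequence.
\begin{itemize}
\item[(1)] For every $t\in[0,t_*)$, the measures $e_k(\cdot,t)\,dx$ converge to a measure $\mu_t$, and $\{\mu_t\}$ is a Brakke flow.
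\item[(2)] $\frac{\e_k}2|\nabla u_k|^2-\frac1{\e_k}W(u_k)\to0$ in $L^1_{loc}(\Omega\times(0,t_*))$.
\item[(3)] For a.e.\ $t$, the density $\theta$ of $\mu_t$ belongs $\mu_t$-a.e.\ to the closure of the set of finite sums of elements of $\mathcal E$. If $\mathcal E$ is finite, $\theta$ is such a sum.
\item[(4)] For every $t$, $u_k(\cdot,t)\to\sum_ia_i\chi_i(\cdot,t)$ in $L^1_{loc}$, where the sets $E_i(t)=\{\chi_i(\cdot,t)=1\}$ form a partition of finite perimeter and
\[
\mu_t\ge\sum_{i<j}\sigma_{ij}\,\Ha^{n-1}\res\big(\partial^*E_i(t)\cap\partial^*E_j(t)\big).
\]
Each $\chi_i$ is continuous in $t$ with values in $L^1_{loc}$, and $\partial_t\chi_i+h\cdot\nabla\chi_i=0$ as measures on $\Omega\times(0,t_*)$.
\end{itemize}
\end{thm}

Theorems \ref{mainmod} and \ref{mainconv} together give Theorem 2. With equal surface tensions, the results of \cite{TW} become available.

\begin{cor}\label{maincor}
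Assume (A1) and (A2) with $n=2$, and let $W$ be given by \eqref{prod} with wells at the vertices of a regular simplex. Let $\sigma=\sigma_{12}$. Then $\{\sigma^{-1}\mu_t\}$ is an integral Brakke flow. Near each point at which it has a static unit density triple junction as a tangent flow, it consists of three smoothly moving curves meeting at $120$ degree angles. If in addition $\Omega=\R^2$ and
\begin{equation}\label{lowent}
\sup_{y\in\R^2,\ s>0}\int(4\pi s)^{-1/2}e^{-|x-y|^2/4s}\,d\mu_0(x)<2\sigma,
\end{equation}
then for $t>0$ it is a classical network flow outside a closed set of parabolic Hausdorff dimension at most $1$.
\end{cor}

\noindent{\bf Remarks:} {\bf(1)} Some condition on $W$ is necessary in Theorem \ref{mainconv}, because rescaled pseudo-profiles violate conclusion (2). In particular, the potentials \eqref{prod} have no planar pseudo-profiles.

\noindent{\bf(2)} Conclusion (4) prevents a phase boundary from disappearing suddenly, which \eqref{brakke} alone would allow. It is the property that distinguishes the flows of \cite{ST} among Brakke flows.

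\noindent{\bf(3)} If $N=3$ and $W$ in Theorem \ref{mainopen} has dihedral symmetry, all connecting orbits have the same energy. The normalized limit is then an integral Brakke flow in $\R^n$.

\noindent{\bf(4)} Theorem \ref{mainconv} applies to stationary solutions, and then yields a stationary varifold with quantized density. By the computation in \cite{Alikakos}, Theorem \ref{mainmod} also implies that $r^{-1}\int_{B_r}\frac12|\nabla v|^2+W(v)$ is non-decreasing in $r$ for every bounded entire solution on $\R^2$.

\section{A priori estimates I: Modica's estimate for entire solutions}
A bounded entire solution has bounded derivatives of all orders. Any sequence of its translates therefore has a subsequence converging locally smoothly to an entire solution. As in \cite{Modica,CGS}, we use this to attain suprema.

\begin{prop}\label{pfun}
Let $v$ be an entire solution on $\R^n$ with values in a compact set $K$, and suppose that $S=\sup\big(\frac12\|\nabla v\|^2-W(v)\big)$ is positive. Assume that
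\begin{equation}\label{Cn}
(W+S)\,\Delta_LW\ge\frac n2|\nabla_LW|^2\quad\mbox{on $K$, for every $L$,}
\end{equation}
with strict inequality for every $L$ outside a set of $\Ha^2$ measure zero. Then $K$ contains an orbit of level $S$.
\end{prop}
{\it Proof}. Put $q=\|\nabla v\|$ and $P=\frac12q^2-W(v)$. Replacing $v$ by a limit of translates, we may assume that $P\le S$ and that equality holds somewhere. We regard $\R^m$ as a subspace of $\R^{m+n}$, and extend $W$ to be independent of the new variables.

{\it Step 1: a lower barrier}. Fix a point at which $P>S/2$, so that $q^2>S$ there, and take it as the origin. After a rotation of $\R^n$,
\[
\partial_\alpha v(0)=s_\alpha e_\alpha,\qquad \alpha=1,\dots,n,
\]
where $s_\alpha\ge0$ and the $e_\alpha\in\R^{m+n}$ are orthonormal. Note that $e_\alpha\in\R^m$ if $s_\alpha>0$. Write $W_\alpha=\nabla W\cdot e_\alpha$ and $W_{\alpha\alpha}=D^2W(e_\alpha,e_\alpha)$. Let $\nabla^\perp W$ be the part of $\nabla W$ orthogonal to all the $e_\alpha$.

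For a vector $\xi\in\R^{m+n}$ to be chosen, set $\xi_\alpha=\xi\cdot e_\alpha$ and define antisymmetric maps $K_ly=(e_l\cdot y)\xi-(\xi\cdot y)e_l$. Let
\[
\tilde q(x)=\sum_\alpha\Big(\exp\Big(\sum_lx_lK_l\Big)e_\alpha\Big)\cdot\partial_\alpha v(x),\qquad\tilde P=\tfrac12\tilde q^2-W(v).
\]
Then $\tilde q\le q$, with equality at $0$. Hence $\tilde P\le P$ near $0$, with equality at $0$.

All the following computations are made at $0$. Since $K_le_\alpha\cdot e_\alpha=0$, the numbers
\[
p_l:=\partial_l\tilde q=\sum_\alpha e_\alpha\cdot\partial_{\alpha l}v
\]
do not depend on $\xi$. Put $p=\sum_lp_le_l$. From $K_le_\alpha=\delta_{l\alpha}\xi-\xi_\alpha e_l$ we obtain
\[
\sum_{l,\alpha}K_le_\alpha\cdot\partial_{\alpha l}v=\xi\cdot(\nabla W-p),\qquad\sum_l|K_le_\alpha|^2=|\xi|^2+(n-2)\xi_\alpha^2 .
\]
Using also $\Delta\partial_\alpha v=D^2W\partial_\alpha v$, we find
\[
\Delta\tilde q=\sum_\alpha s_\alpha W_{\alpha\alpha}+2\xi\cdot(\nabla W-p)-q|\xi|^2-(n-2)\sum_\alpha s_\alpha\xi_\alpha^2 .
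\]
Choose $\xi$ to maximize this expression. With $t_\alpha=s_\alpha/q$, the result is
\[
q\Delta\tilde q=q\sum_\alpha s_\alpha W_{\alpha\alpha}+|\nabla^\perp W|^2+\sum_\alpha\frac{(W_\alpha-p_\alpha)^2}{1+(n-2)t_\alpha}.
\]
Now $\Delta\tilde P=|p|^2+q\Delta\tilde q-|\nabla W|^2-\sum s_\alpha^2W_{\alpha\alpha}$, and $q=\sum s_\alpha$. Therefore
\begin{equation}\label{exact}
\Delta\tilde P=\sum_{\alpha<\beta}s_\alpha s_\beta(W_{\alpha\alpha}+W_{\beta\beta})+\sum_\alpha\Big[p_\alpha^2+\frac{(W_\alpha-p_\alpha)^2}{1+(n-2)t_\alpha}-W_\alpha^2\Big].
\end{equation}
We also have $p_\alpha=t_\alpha W_\alpha+q^{-1}\partial_\alpha\tilde P$. The square bracket is convex in $p_\alpha$, so it is at least its value at $p_\alpha=t_\alpha W_\alpha$ minus $C|\nabla\tilde P|$. That value is
\[
-t_\alpha(1-t_\alpha)\frac{n+(n-2)t_\alpha}{1+(n-2)t_\alpha}\,W_\alpha^2\ \ge\ -n\,t_\alpha(1-t_\alpha)W_\alpha^2=-\frac n{q^2}\sum_{\beta\ne\alpha}s_\alpha s_\beta W_\alpha^2 .
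\]
Substituting in \eqref{exact} and using $q^2=2(W+P)$, we arrive at
\begin{equation}\label{barrier}
\Delta\tilde P\ge\sum_{\alpha<\beta}s_\alpha s_\beta\Big(W_{\alpha\alpha}+W_{\beta\beta}-\frac{n(W_\alpha^2+W_\beta^2)}{2(W+P)}\Big)-C|\nabla\tilde P|.
\end{equation}
The constant $C$ is independent of the chosen point.

{\it Step 2: $P$ is constant}. By \eqref{Cn} and \eqref{barrier}, $\Delta\tilde P\ge-C|\nabla\tilde P|-C(S-P)$ at the point of contact. A smooth function which touches $P$ from above also touches $\tilde P$ from above. Thus $f=S-P\ge0$ is a viscosity solution of $\Delta f\le C|\nabla f|+Cf$ on $\{P>S/2\}$. Hopf's proof of the strong maximum principle applies in this setting \cite{Calabi}. It shows that $\{P=S\}$ is open, and so $P\equiv S$.

{\it Step 3: the orbit}. Each $\tilde P$ now has a local maximum at its point of contact. By \eqref{barrier}, wherever $\nabla v$ has rank at least $2$, equality holds in \eqref{Cn} at $v(x)$ for some $L$. The set of such points is open, and its image would have positive $\Ha^2$ measure if it were non-empty. Hence $\nabla v$ has rank one everywhere, and $|\nabla v|^2=2(W(v)+S)$.

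By the constant rank theorem, we can write locally $v=\gamma\circ r$, where $\gamma$ is an immersed curve parametrized so that $|\gamma'|^2=2(W(\gamma)+S)$. Then $|\nabla r|=1$ and
\[
\gamma''+(\Delta r)\gamma'=\nabla W(\gamma).
\]
Since $\gamma'\cdot\gamma''=\gamma'\cdot\nabla W(\gamma)$, we get $\Delta r=0$ and $\gamma''=\nabla W(\gamma)$. The line field spanned by $\nabla r$ is the orthogonal complement of $\ker\nabla v$, so it is globally defined. Its integral curves are straight lines because $|\nabla r|=1$. The restriction of $v$ to one of these lines is the required orbit. \hfill$\Box$

\noindent{\it Proof of Theorem \ref{mainmod}}. For $S>0$ put $f=\frac12\log(W+S)$. By (B), $\Delta_Lf\ge0$ for every $L$. The sectional curvature of $e^{2f}|dz|^2$ on $L$ is
\[
-e^{-2f}\big(\Delta_Lf+|\nabla f|^2-|\nabla_Lf|^2\big)\le0 .
\]
This metric is complete. By the Cartan--Hadamard theorem, no geodesic of infinite length is bounded, so there is no bounded orbit of level $S$. On the other hand, (B) implies the hypothesis of Proposition \ref{pfun} for $n=2$ and every $S>0$. This proves the gradient estimate.

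The distances defined by $2(W+S)|dz|^2$ are CAT(0), and they decrease to $d_W$ as $S\downarrow0$. The limit $d_W$ is a complete length metric which inherits the four-point condition, so it is CAT(0) \cite[II.1.11, II.3.9]{BH}. A connecting orbit is a local geodesic of $d_W$, and in a CAT(0) space local geodesics are minimizing \cite[II.1.4]{BH}. Its energy is therefore the distance between its end points.

Finally let $W$ be given by \eqref{prod}. Condition (A0) is clear. Away from the wells,
\[
\Delta_L\log W=4\sum_i\frac{\dist(z-a_i,L)^2}{|z-a_i|^4}\ge0,
\]
which is the first part of (B). Suppose that $\Delta_LW(z)=0$. Then $z$ is not a well, all the vectors $z-a_i$ lie in $L$, and $\nabla_LW(z)=0$. It follows that $\sum_i(z-a_i)/|z-a_i|^2=0$, so $z$ lies in the convex hull of the wells, and the wells lie in a plane. Identify one such plane with $\mathbb C$. Then $z$ is a critical point of the polynomial $\prod_i(z-a_i)$, and there are only finitely many of these. \hfill$\Box$

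\section{A priori estimates II: non-concentration of the energy near the wells}
In Sec.\,4--7 we make the assumptions of Theorem \ref{mainconv}, and we usually omit the index $k$. Define
\[
\xi=\frac\e2|\nabla u|^2-\frac{W(u)}\e,\qquad T=eI-\e\nabla u^{\top}\nabla u,\qquad J=-\e\nabla u^{\top}\partial_tu .
\]
Equation \eqref{AC} gives
\begin{equation}\label{ident}
\dv T=J,\qquad\partial_te+\dv J=-\e|\partial_tu|^2,\qquad|J|^2\le2e\cdot\e|\partial_tu|^2 .
\end{equation}
By (A1) and interior parabolic estimates at scale $\e$, on each compact subset of $\Omega\times(0,t_*)$ and for all large $k$ we have
\begin{equation}\label{grad}
\e^l|\nabla^lu|\le C(l,n,W,E_1),\qquad l=1,2,\dots
\end{equation}
For a fixed time $t>0$ and $\phi\in C^1_c(\Omega)$, we write
\[
g=\phi^2\e|\partial_tu|^2+|\nabla\phi|^2e .
\]
Estimates of the following type appear in \cite{Bethuel,DFWW}.

\begin{lemma}\label{wells}
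There exist $s_0,\kappa\in(0,1)$ and $C$, depending only on $n,W,E_1$, such that whenever \eqref{grad} holds on $\spt\phi$ and $0<s\le s_0$,
\begin{align}
\int_{\{\delta(u)<s\}}\phi^2e&\le Cs^\kappa\int\phi^2e+C\e^2\int g,\label{tail}\\
\int\phi^2e&\le\frac C\e\int_{\{\delta(u)\ge s_0\}}\phi^2+C\e^2\int g.\label{core}
\end{align}
\end{lemma}
{\it Proof}. Choose $s_0$ so that the balls $B_{2s_0}(a_i)$ are disjoint and $W$ is uniformly convex on each of them. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\psi(z)=\sum_i\chi(|z-a_i|/s)(z-a_i)$. Then $|D\psi|\le C$ and $\psi\cdot\nabla W\ge c|\psi|^2$ everywhere. On $\{\delta<s\}$ we have $D\psi=I$ and $\psi\cdot\nabla W\ge cW$.

Multiplying \eqref{AC} by $\e\phi^2\psi(u)$ and integrating gives
\[
\int\phi^2\Big(\e\nabla u:\nabla\psi(u)+\frac{\psi\cdot\nabla W}\e\Big)\le\int\e|\psi|\big(\phi^2|\partial_tu|+2|\phi||\nabla\phi||\nabla u|\big).
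\]
The right-hand side is at most $\frac c{2\e}\int\phi^2|\psi|^2+C\e^2\int g$. Writing $\omega(s)$ for the left-hand side of \eqref{tail}, we obtain
\[
\omega(s)\le C\big(\omega(2s)-\omega(s)\big)+C\e^2\int g .
\]
Add $C\omega(s)$ to both sides and iterate to get \eqref{tail}. The case $s=s_0$, together with $e\le C/\e$, gives \eqref{core}. \hfill$\Box$

\begin{lemma}\label{disc}
Let $\phi\in C_c^1(\Omega)$, let $I'\subset(0,t_*)$ be compact, and let $\eta>0$. There exists $C_\eta$ such that, for all large $k$ and all $t\in I'$,
\[
\int\phi^2\xi^+\,dx\le\eta+C_\eta\e^2\Big(1+\int_\Omega\e|\partial_tu|^2\,dx\Big).
\]
\end{lemma}
{\it Proof}. We claim that for each $\eta'>0$ there exists $R$ such that, for large $k$,
\begin{equation}\label{ptw}
\e\,\xi(x,t)\le\eta'+R\,\e^{4-n}\int_{B_{R\e}(x)}|\partial_tu(\cdot,t)|^2\qquad\mbox{on }\spt\phi\times I' .
\end{equation}
If not, \eqref{ptw} fails along a sequence with $R\to\infty$ and $R\e\to0$. The corresponding maps $v(y)=u(x+\e y,t)$ satisfy
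\[
\int_{B_R}|\Delta v-\nabla W(v)|^2\le C/R,
\]
because $\e\xi$ is bounded. By \eqref{grad}, a subsequence converges to a bounded entire solution with $\frac12|\nabla v|^2-W(v)\ge\eta'$ at $0$. This contradicts the Modica property.

On $\{\delta(u)\ge s\}$ we have $1/\e\le C_se$. Integrating \eqref{ptw} over this set gives
\[
\int_{\{\delta(u)\ge s\}}\phi^2\xi^+\le C_s\eta'\int\phi^2e+CR^{n+1}\e^2\int_\Omega\e|\partial_tu|^2 .
\]
On the complement we use $\xi^+\le e$ and \eqref{tail}. Choose first $s$ and then $\eta'$ small. \hfill$\Box$

\section{A priori estimates III: a lower bound for the density}
The method of the next lemma is that of \cite{DGPR}: the divergence controls the Fisher information in $n-1$ directions, and the heat kernel controls it in the remaining one. We give a proof of the version that we need. Let $G_s=(4\pi s)^{-n/2}e^{-|x|^2/4s}$.

\begin{lemma}\label{entropy}
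Let $0<\lambda<1$. Let $w_0>0$ be a smooth, exponentially decaying function on $\R^n$, and let $\Sigma_0$ be a smooth symmetric matrix field. Assume that $|\nabla^lw_0|+|\nabla^l\Sigma_0|\le C_lw_0$ for each $l$, and that
\begin{equation}\label{cone}
w_0I-\Sigma_0\ge0,\qquad\tr(w_0I-\Sigma_0)\le(2-2\lambda)w_0 .
\end{equation}
Put $\mass=\int w_0$, $D=\int|\dv\Sigma_0|^2/w_0$, $w_s=G_s*w_0$ and $H(s)=\int w_s\log w_s$. Then, for $0<\e<R$,
\[
H(\e^2)\le H(R^2)+\mass\log(R/\e)+C(n,\lambda)\,(\mass+R^2D).
\]
\end{lemma}
{\it Proof}. Write $w=w_s$, $\Sigma=G_s*\Sigma_0$, $A=\Sigma/w$ and $p=\nabla\log w$. The hypotheses justify all the integrations by parts below. Condition \eqref{cone} is preserved by convolution. So the eigenvalues $\lambda_1\le\dots\le\lambda_n$ of $A$ lie in $[-1,1]$, and $\lambda_2\ge\lambda$.

The heat equation and the Cauchy--Schwarz inequality give
\begin{equation}\label{heat}
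H'(s)=-\int w|p|^2,\qquad\frac d{ds}\int w|A|^2=-2\int w|\nabla A|^2,\qquad\int\frac{|\dv\Sigma|^2}w\le D .
\end{equation}
The function $\log w+|x|^2/4s$ is convex, being the logarithm of an integral of exponentials of linear functions. Thus $\nabla p\ge-I/2s$. Moreover $\dv\Sigma=w(Ap+\dv A)$, so
\begin{equation}\label{Ap}
|Ap|\le|\dv\Sigma|/w+C|\nabla A| .
\end{equation}

Let $\chi\in[0,1]$ be a smooth function of $\lambda_1$, equal to $1$ for $\lambda_1\le\lambda/4$ and to $0$ for $\lambda_1\ge\lambda/2$. Near $\spt\chi$ the eigenvalue $\lambda_1$ is simple. Its unit eigenvector $\nu$ is smooth up to sign there, and $|\nabla\nu|+|\nabla\chi|\le C|\nabla A|$. Every expression below is even in $\nu$.

On $\spt\chi$ we have $|p-(p\cdot\nu)\nu|\le C|Ap|$. Where $\chi<1$, and in particular where $\nabla\chi\ne0$, we have $|p|\le C|Ap|$. Consequently
\[
|p|^2\le\chi(p\cdot\nu)^2+C|Ap|^2 .
\]
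Set $Y=\chi\big((\dv\nu)\nu-\nabla_\nu\nu\big)$. Integration by parts gives
\[
\int w\chi(p\cdot\nu)^2=-\int w\Big[\chi\,\nu\cdot(\nabla p)\nu+Y\cdot p+2\chi\,\nabla_\nu\nu\cdot p+(\nu\cdot\nabla\chi)(\nu\cdot p)\Big].
\]
The first term contributes at most $\mass/2s$. The second contributes $\int w\dv Y$, and $|\dv Y|\le C|\nabla A|^2$ because
\[
\dv\big((\dv\nu)\nu-\nabla_\nu\nu\big)=(\dv\nu)^2-\tr\big((\nabla\nu)^2\big).
\]
The last two terms in the bracket are bounded by $C|\nabla A||Ap|$, since $\nabla_\nu\nu\perp\nu$. With \eqref{heat} and \eqref{Ap}, we conclude that
\[
-H'(s)\le\frac\mass{2s}+C\int w|\nabla A|^2+CD .
\]
Integrate over $(\e^2,R^2)$. By \eqref{heat}, $\int_0^\infty\!\int w|\nabla A|^2\le n\mass/2$, and the lemma follows. \hfill$\Box$

\begin{prop}\label{lower}
Fix $t>0$. Suppose that, along a subsequence, $\int_\Omega\e|\partial_tu(\cdot,t)|^2$ is bounded and $e(\cdot,t)\,dx\to\mu$. Then $\limsup_{r\to0}r^{1-n}\mu(B_r(x))>0$ for $\mu$-a.e.\ $x$.
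\end{prop}
{\it Proof}. We may assume that $\e|\partial_tu|^2dx$ converges to a finite measure $\alpha$. Let $x_0\in\spt\mu$ and $B_{4r}(x_0)\subset\Omega$, and take $x_0=0$. Choose $\phi\in C^\infty_c(B_{2r})$ with $0\le\phi\le1$, $\phi=1$ on $B_r$ and $|\nabla\phi|\le2/r$. Let $Z=\{\delta(u)\ge s_0\}\cap\spt\phi$. Let $\zeta$ be the multiple of $\exp\big(-\beta\sqrt{1+|x/\e|^2}\big)$ with integral $1$, where $\beta>0$ is to be chosen. Define
\[
w_0=\zeta*(\phi^2e+\e^2g),\qquad\Sigma_0=\zeta*(\phi^2T+\e^2gI).
\]

{\it Step 1: the hypotheses of Lemma \ref{entropy}}. Apply \eqref{core} with $\phi\sqrt{\zeta(x-\cdot)}$ in place of $\phi$. Since $|\nabla\zeta|\le\beta\zeta/\e$, the new error term is at most $C\beta^2\zeta*(\phi^2e)$. We fix $\beta$ so small that it can be absorbed. This yields
\begin{equation}\label{wup}
w_0\le C\,\zeta*\big(\e^{-1}\phi^2{\bf 1}_Z+\e^2g\big)\le C\,\zeta*\big(\e^{-1}\phi^2W(u)+\e^2g\big).
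\end{equation}
The matrix $w_0I-\Sigma_0=\zeta*(\phi^2\e\nabla u^\top\nabla u)$ is non-negative, and its trace is $2w_0-2\zeta*(\e^{-1}\phi^2W(u)+\e^2g)$. So \eqref{cone} holds with $\lambda=\lambda(n,W,E_1)$. By \eqref{ident},
\[
|\dv\Sigma_0|\le C\,\zeta*\sqrt{(\phi^2e+\e^2g)\,g}\le C\sqrt{w_0\,(\zeta*g)} .
\]
Hence $D\le C\int g$, which is bounded as $k\to\infty$. Also $\mass\to\mu(\phi^2)>0$.

{\it Step 2: the entropy at scale $\e$}. Put
\[
f(x)=\max\big\{e^{-\dist(x,Z)/\e},\ \e^2e^{-|x|}\big\},\qquad E=\int_{B_{3r}}e .
\]
By \eqref{grad}, a ball of radius $c\e$ centered in $Z$ carries energy at least $c\e^{n-1}$. Thus $Z$ is covered by at most $CE\e^{1-n}$ balls of radius $\e$, and $\int f\le C\e(E+\e)$.

We have $G_{\e^2}*\zeta\le C\zeta$, so \eqref{wup} holds for $w_{\e^2}$ as well. Use $-\log f\le\dist(x,Z)/\e$ against the first term in \eqref{wup}, and $-\log f\le2|\log\e|+|x|$ against the second. This gives
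\[
-\int w_{\e^2}\log f\le\frac C\e\int_Z\phi^2+o(1)\le C\mass+o(1).
\]
Jensen's inequality now shows that
\[
H(\e^2)\ge\mass\log\frac\mass{\int f}+\int w_{\e^2}\log f\ge\mass\log\frac\mass{\e(E+\e)}-C\mass-o(1).
\]

{\it Step 3: conclusion}. Since $w_{r^2}\le\mass r^{-n}$, we have $H(r^2)\le\mass\log(\mass r^{-n})$. Apply Lemma \ref{entropy} with $R=r$. The terms in $\log\e$ cancel, and letting $k\to\infty$ we obtain
\[
\log\frac{r^{n-1}}{\mu(\overline B_{3r})}\le C+C\,\frac{r^2\alpha(B_{2r})+\mu(B_{2r})}{\mu(B_r)} .
\]
For $\mu$-a.e.\ $x_0$, the ratio $\alpha(B_{2r})/\mu(B_{2r})$ stays bounded as $r\to0$, and $\mu(\overline B_{3r})/\mu(B_r)$ stays bounded along some sequence $r\to0$. Along that sequence the right-hand side is bounded. \hfill$\Box$

\section{Blow-up analysis and quantization of the energy}
\begin{prop}\label{slice}
Under the hypotheses of Proposition \ref{lower}, the measure $\mu$ is rectifiable. Its density $\theta$ belongs $\mu$-a.e.\ to the closure of the set of finite sums of elements of $\mathcal E$.
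\end{prop}
{\it Proof}. {\it Step 1: rectifiability}. Pass to a subsequence such that $\e\nabla u^\top\nabla u\,dx\to M\mu$ and $\e|\partial_tu|^2dx\to\alpha$. We have $M\ge0$. Since $\e|\nabla u|^2=e+\xi$, Lemma \ref{disc} gives $\tr M\le1$. Thus $I-M$ has rank at least $n-1$. By \eqref{ident}, $\dv((I-M)\mu)$ is a Radon measure. Proposition \ref{lower} and Lemma \ref{divlem}(2) show that $\mu$ is rectifiable.

Lemma \ref{divlem}(1), applied to the rows of $(I-M)\mu$, gives $M\nu=\nu$. Together with $M\ge0$ and $\tr M\le1$, this forces
\begin{equation}\label{Mnu}
M=\nu\otimes\nu\qquad\mu\mbox{-a.e.}
\end{equation}

{\it Step 2: blow-up}. At $\mu$-a.e.\ point, $\mu$ has an approximate tangent plane with density $\theta>0$, the point is a Lebesgue point of $M$, and $\alpha(B_r)=O(r^{n-1})$. Fix such a point, and choose coordinates $(x',x_n)$ centered there in which the plane is $\{x_n=0\}$. Parabolic rescaling by $r$ replaces $\e$ by $\e/r$ and multiplies $\alpha$ by $r^{3-n}$. A diagonal argument therefore gives a new sequence, still denoted by $u_k$, with $\e_k\to0$. It satisfies \eqref{grad}, and at the time under consideration
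\begin{equation}\label{flat}
e\,dx\to\theta\,\Ha^{n-1}\res\{x_n=0\},\qquad\e|\nabla'u|^2+\e|\partial_tu|^2\to0\ \mbox{ in }L^1_{loc}(\R^n).
\end{equation}
Here $\nabla'$ is the gradient in $x'$. We write $B'_r$ for balls in $\R^{n-1}$.

Let $\chi(x_n)$ be a cut-off function supported in $(-\frac34,\frac34)$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\rho_k(x')=\int\chi e\,dx_n$. We claim that
\begin{equation}\label{const}
\rho_k\to\theta\quad\mbox{in measure on }B'_{1/2}.
\end{equation}
The argument is that of Allard's strong constancy lemma \cite{Allard}. Multiply the first $n-1$ components of $\dv T=J$ by $\chi$ and integrate in $x_n$. This gives $\nabla'\rho_k=\dv X_k+Y_k$, where
\[
(X_k)_{il}=\int\chi\e\,\partial_iu\cdot\partial_lu\,dx_n,\qquad(Y_k)_i=\int\big(\chi J_i-\chi'\e\,\partial_iu\cdot\partial_nu\big)\,dx_n .
\]
Both tend to $0$ in $L^1_{loc}$ by \eqref{flat}. Cut them off outside $B_1'$, and let $\pi_k$ be the Newtonian potential of $\dv\dv X_k+\dv Y_k$. Then $\pi_k\to0$ in distributions. By the weak $(1,1)$ estimate for singular integrals, $\pi_k\to0$ locally in measure as well. The function $\rho_k-\pi_k$ is harmonic in $B'_1$ and converges to $\theta$ in distributions, hence locally uniformly. This proves \eqref{const}.

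{\it Step 3: a good line}. Fix $s\in(0,s_0]$, and define on $B'_1$
\begin{gather*}
b_k=\int_{-1}^1\big(\e|\nabla'u|^2+\e|\partial_tu|^2+{\bf 1}_{\{|x_n|>1/4\}}\,e\big)\,dx_n,\\
\tau_k=\int\chi\,{\bf 1}_{\{\delta(u)<s\}}\,e\,dx_n .
\end{gather*}
By \eqref{flat}, $b_k\to0$ in $L^1(B_1')$, so its maximal function $b_k^*$ tends to $0$ in measure. By \eqref{tail}, $\limsup_k\int_{B'_{1/2}}\tau_k\le Cs^\kappa$, with $C$ independent of $s$. We can therefore choose $x_k'\in B'_{1/2}$ such that, for large $k$,
\begin{equation}\label{line}
\rho_k(x_k')\to\theta,\qquad b_k^*(x_k')\to0,\qquad\tau_k(x_k')\le Cs^\kappa .
\end{equation}

Let $Z_k$ be the set of $y\in[-\frac34,\frac34]$ with $\delta(u(x_k',y))\ge s$. By \eqref{grad}, $e\ge c_s/\e$ within distance $c_s\e$ of $(x_k',y)$ for each $y\in Z_k$. Since $b_k^*(x_k')\to0$, it follows that $Z_k\subset[-\frac13,\frac13]$ for large $k$. Since $\rho_k(x_k')$ is bounded, $Z_k$ is covered by a bounded number of intervals of length $\e$.

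Passing to a subsequence, we find points $y_k^1,\dots,y_k^\ell\in Z_k$ (possibly none) whose mutual distances divided by $\e$ tend to infinity, and such that $Z_k$ lies within $O(\e)$ of them. We may assume that the maps $u((x_k',y_k^i)+\e\,\cdot)$ converge locally smoothly. For each $R$, the integral over $B_R$ of the squares of their $x'$-derivatives is at most $CR^{n-1}b_k^*(x_k')$. The same bound holds for the square of the error in the stationary equation. Each limit is thus a bounded orbit $\gamma_i(x_n)$, with $\delta(\gamma_i(0))\ge s$.

Let $E_i$ be the energy of $\gamma_i$. Fatou's lemma gives $\sum_iE_i\le\theta$, so each $\gamma_i$ is a connecting orbit. The contribution to $\rho_k(x_k')$ from outside $Z_k$ is $\tau_k(x_k')$. Hence, by \eqref{line},
\[
\sum_{i=1}^\ell E_i\le\theta\le\sum_{i=1}^\ell E_i+Cs^\kappa .
\]
Since $s$ is arbitrary, the proposition follows. \hfill$\Box$

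\section{Convergence to a Brakke flow: Proof of Theorem \ref{mainconv}}
By \eqref{ident}, for $\phi\in C^1_c(\Omega\times[0,t_*))$ we have
\begin{equation}\label{enid}
\int\phi\,e\,dx\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(-\phi\,\e|\partial_tu|^2+\nabla\phi\cdot J+e\,\partial_t\phi\big)\,dx\,dt .
\end{equation}
In particular, for each $\phi\in C^1_c(\Omega)$ there is a constant $C_\phi$ such that $\int\phi^2e\,dx-C_\phi t$ is non-increasing. Helly's theorem and a diagonal argument give a subsequence with $e(\cdot,t)\,dx\to\mu_t$ for every $t$.

By (A2) and Fatou's lemma, for a.e.\ $t$ the integral $\int_\Omega\e|\partial_tu|^2dx$ is bounded along a further subsequence. Proposition \ref{slice} then shows that $\mu_t$ is rectifiable and proves (3). Here we note that the set of finite sums of elements of $\mathcal E$ is closed when $\mathcal E$ is finite.

Put $\mu=\mu_t\,dt$. We may assume that, as measures on $\Omega\times(0,t_*)$,
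\[
\e\nabla u^\top\nabla u\to M\mu,\qquad J\to h\mu,\qquad\e|\partial_tu|^2\to\alpha,
\]
where $h\in L^2(\mu)$ by \eqref{ident}. Integrating the estimate of Lemma \ref{disc} in time shows that $\xi^+\to0$ in $L^1_{loc}$, so $\tr M\le1$. For a.e.\ $t$, \eqref{ident} gives $\dv((I-M)\mu_t)=h\mu_t$. As in \eqref{Mnu}, we conclude that $M=\nu\otimes\nu$. Thus $h(\cdot,t)$ is the mean curvature of $\mu_t$. Moreover $\xi$ converges weakly to $(\tr M-1)\mu=0$. Together with $\xi^+\to0$, this proves (2).

For any continuous vector field $X$, passing to the limit in $\e|\partial_tu+(\nabla u)X|^2\ge0$ gives
\[
\alpha\ge(2h\cdot X-MX\cdot X)\mu\ge(2h\cdot X-|X|^2)\mu .
\]
Hence $\alpha\ge|h|^2\mu$. The integral of $|J|+e$ over $\Omega\times I'$ is at most $C|I'|^{1/2}$ for short intervals $I'$, so these terms do not concentrate at $t_1$ or $t_2$. Letting $k\to\infty$ in \eqref{enid} with $\phi\ge0$, we obtain \eqref{brakke}. This proves (1).

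For (4) we use the functions $\Phi_i=d_W(a_i,\cdot)$, as in \cite{Baldo}. They satisfy
\[
|\nabla\Phi_i(u)|\le e,\qquad|\partial_t\Phi_i(u)|^2\le2e\cdot\e|\partial_tu|^2 .
\]
So $\Phi_i(u_k)$ is bounded in $BV_{loc}$ at each time, and is uniformly $\frac12$-H\"older continuous in time with values in $L^1$. Also $W(u_k)\to0$ in $L^1$ at each time. Along a subsequence, therefore, $u_k(\cdot,t)\to u_\infty(\cdot,t)=\sum_ia_i\chi_i(\cdot,t)$ for every $t$, and $\chi_i$ is continuous in time.

We have $|\nabla\Phi_i(u_\infty)|\le\mu_t$, and $\Phi_i(u_\infty)$ jumps by $\sigma_{ij}$ across $\partial^*E_i\cap\partial^*E_j$. This gives the lower bound for $\mu_t$. The same inequalities show that the space-time derivative of $\Phi_i(u_\infty)$ is absolutely continuous with respect to $\mu$. So is that of $\chi_i$, which is a Lipschitz function of $\Phi_i(u_\infty)$.

We finish with an observation used in \cite{MR,ST}. By \eqref{ident}, the space-time vector measure $(h,1)\mu$ has divergence $-\alpha$. By Lemma \ref{divlem}(1), the vector $(h,1)$ is tangent to the space-time reduced boundary of $\{\chi_i=1\}$ at $\mu$-a.e.\ point of that boundary. This is the equation $\partial_t\chi_i+h\cdot\nabla\chi_i=0$. \hfill$\Box$

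\noindent{\it Proof of Corollary \ref{maincor}}. By symmetry, all the $\sigma_{ij}$ are equal to $\sigma$. Theorems \ref{mainmod} and \ref{mainconv} show that $\{\sigma^{-1}\mu_t\}$ is an integral Brakke flow. By \cite[Th.\,1]{TW}, a planar integral Brakke flow is a smoothly moving triple junction near any point where it has a static unit density triple junction as a tangent flow. By \cite[Th.\,2]{TW}, it is classical outside a closed set of parabolic dimension at most $1$, provided that every static tangent flow has density less than $2$. Under \eqref{lowent} this proviso holds at all positive times, by Huisken's monotonicity formula \cite{Huisken}. \hfill$\Box$

\section{Open sets of potentials: Proof of Theorem \ref{mainopen}}
In this section $m=2$, and we write
\[
\mathcal D(W)=W\Delta W-\frac n2|\nabla W|^2 .
\]
When $n\ge3$, $\mathcal D(W)$ takes negative values near every non-degenerate well. However, Proposition \ref{pfun} requires \eqref{Cn} only on the range of the solution. We shall build a potential which confines all bounded entire solutions to a set on which $\mathcal D(W)\ge0$.

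\begin{lemma}\label{local}
Let $K\subset\R^2$ be compact with connected complement, and let $S_0\ge0$. Suppose that $\Delta W>0$ and $\mathcal D(W)+S_0\Delta W\ge0$ on $K$. Then every entire solution $v:\R^n\to K$ satisfies $\frac12\|\nabla v\|^2\le W(v)+S_0$.
\end{lemma}
{\it Proof}. Otherwise Proposition \ref{pfun} gives an orbit in $K$ of some level $S>S_0$. The function $\log(W+S)$ is strictly subharmonic on a neighborhood $O$ of $K$. Since $K$ is polynomially convex, there is a smooth, strictly subharmonic exhaustion function $\rho$ on $\R^2$ which is negative on $K$ and positive outside $O$ \cite[Th.\,2.6.11]{Hormander}.

Let $\Psi\ge0$ be smooth, convex and non-decreasing, equal to $0$ on a neighborhood of $\rho(K)$, and with $\Psi'$ sufficiently large on $[0,\infty)$. Then $f=\log(W+S)+\Psi(\rho)$ is subharmonic on $\R^2$. The metric $e^f|dz|^2$ is complete, has non-positive curvature, and agrees with $(W+S)|dz|^2$ near $K$. It therefore has no bounded geodesic of infinite length, a contradiction. \hfill$\Box$

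\noindent{\it Proof of Theorem \ref{mainopen}}. {\it Step 1: the construction}. Near each well $a_i$, use orthonormal coordinates $y=(y_1,y_2)$ centered at $a_i$, with the $y_1$-axis pointing towards $0$. Put $\tau=1/(2n^2)$ and
\[
Q=y_1^2+ny_2^2,\qquad\psi=|y_2|-\tau y_1 .
\]
Then $\mathcal D(Q)\ge2(y_1^2-n^3y_2^2)$. From this and a direct check,
\begin{equation}\label{Q}
\mathcal D(Q)\ge|y|^2\ \mbox{ if }\psi\le0,\qquad2n|y_2|-2\tau y_1\ge\tau|y|\ \mbox{ if }\psi>0 .
\end{equation}

Fix a small $r_0>0$. Choose a smooth function $W_0\ge0$ with dihedral symmetry which vanishes only at the wells and is constant outside a large ball. We require it to equal $1+|z|^2$ near $0$, and to equal $Q$ on a neighborhood of each $\overline B_{2r_0}(a_i)$. Let $\mathcal T$ be the union of the segments $[0,a_i]$. On $\mathcal T$ we have $\mathcal D(W_0)>0$ near $0$ and, except at $a_i$, near $\overline B_{2r_0}(a_i)$. Along the middle part of each segment, add to $W_0$ a large multiple of $y_2^2$ times a cut-off function. On $\mathcal T$ this increases $\Delta W_0$ without changing $W_0$ or $\nabla W_0$. So we may assume that the open set $G=\{\mathcal D(W_0)>0\}$ contains $\mathcal T$ minus the wells.

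Let $D$ be a smooth, simply connected, symmetric domain obtained by smoothing the union of the discs $B_{r_0}(a_i)$ and a thin neighborhood of $\mathcal T$. We arrange that
\begin{itemize}
\item[(i)] in $\overline B_{2r_0}(a_i)\cap\{|y_2|\geq\tau y_1/2\}$, the set $\overline D$ coincides with $\overline B_{r_0}(a_i)$;
\item[(ii)] $\overline D\setminus\bigcup_i\overline B_{r_0}(a_i)\subset G$.
\end{itemize}
In particular $\Delta W_0>0$ on $\overline D$.

Let $\Phi$ map the exterior of $D$ conformally onto the exterior of the unit disc, fixing $\infty$. Let $d$ be a smooth function equal to $|\Phi|-1$ outside $D$ and negative in $D$. Outside $D$ we have $c\le|\nabla d|\le C$ and $|D^2d|\le C$. For $s\ge0$, the set $\{d\le s\}$ is compact with connected complement.

Finally, let $F$ be the smooth function with $F=0$ on $(-\infty,0]$ and $F''(s)=e^{s-1/s}$ for $s>0$. It satisfies
\begin{equation}\label{F}
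0\le F\le F'\le F''\le C(1+F).
\end{equation}
We define
\[
W_*=W_0+F(\Lambda d),
\]
where $\Lambda$ is large. Let $W$ be as in the theorem, with $\eta$ small, and let $v$ be a bounded entire solution on $\R^n$. Below, $c$ and $C$ are independent of $\Lambda$, $\eta$ and $v$, and $o(1)$ refers to $\Lambda\to\infty$.

{\it Step 2: confinement near $D$}. By \eqref{F}, $\Delta(F(\Lambda d))\ge c\Lambda^2F''(\Lambda d)$ for large $\Lambda$. Since $\Delta W_0\ge c$ on a fixed neighborhood of $\overline D$, we have on all of $\R^2$
\[
\Delta W\ge c\big(1+\Lambda^2F''(\Lambda d)\big),\qquad|\nabla W|^2\le C\big(1+\Lambda^2F'(\Lambda d)^2\big).
\]
Hence $|\nabla W|^2/\Delta W\le C(1+F(\Lambda d))$.

Suppose that $d_*=\sup d(v)$ is positive. Lemma \ref{local} with $K=\{d\le d_*\}$ gives $|\nabla v|^2\le C(1+F(\Lambda d_*))$. For a limit of translates of $v$ which attains $d_*$, at the maximum point we have
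\[
0\ge\Delta(d(v))\ge\nabla d\cdot\nabla W-C|\nabla v|^2\ge(c\Lambda-C)F'(\Lambda d_*)-C .
\]
Therefore $\Lambda F'(\Lambda d_*)\le C_1$, with $C_1$ independent of $\Lambda$. Define $d_1>0$ by $\Lambda F'(\Lambda d_1)=C_1$. Then $d_1=o(1)$, and in all cases $d(v)\le d_1$.

{\it Step 3: confinement to a cone at each well}. Suppose that $\psi$ has a positive maximum on the intersection of $\overline B_{2r_0}(a_i)$ with the closure of the range of $v$, attained at a point $y$. By (i) and Step 2, $y$ is an interior point of this disc. Let $\ell=\pm y_2-\tau y_1$, with the sign chosen so that $\ell(y)=\psi(y)$. Since $\ell\le\psi$, a limit of translates of $v$ gives a local maximum of $\ell(v)$ at a point where $v=y$. Hence $\nabla\ell\cdot\nabla W(y)\le0$.

On the other hand, $\nabla\ell\cdot\nabla Q\ge\tau|y|$ by \eqref{Q}. Also $|\nabla(W-W_*)|\le C\eta|y|$, because both gradients vanish at $a_i$. The term $\Lambda F'(\Lambda d)\nabla\ell\cdot\nabla d$ vanishes unless $0<d(y)\le d_1$. In that case (i) shows that $|y|\ge r_0$, and that $\nabla d$ differs by $o(1)$ from a positive multiple of $y$. As $\nabla\ell\cdot y>0$ and $\Lambda F'\le C_1$, this term is at least $-o(1)$. So $\nabla\ell\cdot\nabla W(y)>0$, a contradiction.

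We conclude that $v$ takes its values in
\[
K=\{d\le d_1\}\setminus\bigcup_i\big(B_{2r_0}(a_i)\cap\{\psi>0\}\big).
\]
This set is compact and has connected complement.

{\it Step 4: the Modica property}. On $K\cap B_{r_0/2}(a_i)$, \eqref{Q} gives $\mathcal D(W)\ge(1-C\eta)|y|^2$. By (i), (ii) and \eqref{Q}, the rest of $K$ lies in a fixed compact subset of $G$ when $\Lambda$ is large. There, with $p=\Lambda F'(\Lambda d)\in[0,C_1]$, we have
\[
W\ge W_0-\eta,\quad\Delta W\ge\Delta W_0+c\Lambda p-C\eta,\quad|\nabla W|\le|\nabla W_0|+Cp+C\eta .
\]
Consequently $\mathcal D(W)\ge\mathcal D(W_0)+(c\Lambda-C)p-C\eta>0$. Thus $\mathcal D(W)>0$ on $K$ except at the wells. Lemma \ref{local} with $S_0=0$ gives \eqref{modica}.

{\it Step 5: connecting orbits}. A connecting orbit may be viewed as a bounded entire solution, so it lies in $K$. It is a geodesic of $W|dz|^2$. By Step 4, this metric has negative curvature on $K$ minus the wells. An orbit converging to a well does so along an eigendirection of $D^2W(a_i)$, by the usual asymptotics on the stable manifold. For small $\eta$, only one such ray lies in the cone $\{\psi\le0\}$. So all orbits converging to $a_i$ are tangent there.

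Suppose that an orbit intersects itself, or joins a well to itself, or that two distinct orbits have the same end points. Then there is a Jordan domain $O$ bounded by at most two arcs of orbits. Since $\R^2\setminus K$ is connected, $O\subset K$. The wells lie on $\partial K$, so $O$ contains none of them.

If a vertex of $O$ is a well, cut it off by a circular arc of radius $r$. As $r\to0$, the total geodesic curvature of this arc tends to $0$, and the two new exterior angles tend to $\pi/2$. In the limit, then, each of the at most two vertices contributes at most $\pi$ to the Gauss--Bonnet formula. The integral of the curvature over $O$ is negative, so the total is less than $2\pi$. This contradiction completes the proof. \hfill$\Box$

\end{document}
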